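\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Wass}{\mathcal W}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ud}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\mkt}{\mathrm{mkt}}
\DeclareMathOperator{\osc}{osc}

\title{Robustness of path-dependent prices\\ and realized quadratic variation}
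\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how far the price of a path-dependent derivative can move when the
volatility of a diffusion model is mis-specified. The payoff is only assumed to
be Lipschitz in the supremum norm, and no Markov property or regularity is asked
of the market volatility. Let $A$ be the cumulated relative difference between
realized variance and model variance. We prove that if
$|A(t)-A(s)|\le\delta\sqrt{t-s}+\delta^2$, then the market path can be coupled
with a path of the model at distance $O(\delta\log^{7/2}(1/\delta))$, in any
dimension. The bound is optimal up to the power of the logarithm, and the
exponent $1/2$ cannot be lowered. The classical time-change argument only gives
the order $\sqrt\delta$.

We deduce a pathwise super-hedging bound that needs neither smoothness nor
convexity of the payoff. We also show that, up to logarithms, the Euler scheme of
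a scalar or uniformly elliptic diffusion has order one in Wasserstein distance on
path space, and that the Koml\'os--Major--Tusn\'ady approximation extends to
martingales with bounded increments and constant conditional covariance.
\end{abstract}

\section*{Introduction}

An agent who prices and hedges in a diffusion model is exposed to the difference
between the model volatility $\sigma$ and the volatility $\sigma^{\mkt}$ that the
market realizes. El Karoui, Jeanblanc-Picqu\'e and Shreve \cite{EJS} computed
this exposure for European claims. Using the functional calculus of Cont and
Fourni\'e \cite{CF}, Riga \cite[Chapter 4]{Riga} obtained it path by path for
path-dependent claims. If the claim has a smooth pricing functional $F$, the error
of the delta hedge along a price path $\omega$ is
\[
\frac12\int_0^T\big(\sigma^2-(\sigma^{\mkt})^2\big)\,\omega^2\,\nabla_\omega^2F\,\ud t
=-\frac12\int_0^T\sigma^2\omega^2\,\nabla_\omega^2F\,\ud A,
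\qquad
A(t):=\int_0^t\Big(\frac{(\sigma^{\mkt})^2}{\sigma^2}-1\Big)\ud u .
\]
This proves robustness when the Gamma $\nabla_\omega^2F$ is positive and the model
overestimates the volatility.

The formula leaves a quantitative question open. How large is the error for a
general claim, and which feature of the realized volatility determines it? A
payoff that is merely Lipschitz need not have a Gamma. Moreover, the volatility is
often wrong at almost every instant and right on average. This happens when it is
driven by a fast factor, and also when the model is replaced by a simulation
scheme or by a tree. Bounds in terms of $|\sigma^{\mkt}-\sigma|$ miss this
cancellation.

We answer the question for prices: the relevant quantity is the
\emph{$\frac12$-H\"older norm of $A$}. If this norm is at most $\delta$, every
Lipschitz payoff is mispriced by at most $C\delta\log^{7/2}(1/\delta)$. In fact
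the market can be coupled with the model at that distance in every $L^p$
(Theorem~\ref{thm:main}). No weaker H\"older norm has this property
(Proposition~\ref{prop:sharp}). The theorem has the following consequences.
\begin{enumerate}[(i)]
\item The model price plus $C\delta\log^{7/2}(1/\delta)$ super-hedges the claim
pathwise on the scenarios where $A$ satisfies the bound.
\item The Euler scheme with $n$ steps is within $Cn^{-1}\log^{9/2}n$ of a scalar
or uniformly elliptic diffusion, in Wasserstein distance on path space.
\item Trees driven by bounded martingale differences are within
$Cn^{-1/2}\log^4n$ of their diffusion limit.
\item A volatility factor with mean-reversion time $\eps$ changes the price of any
Lipschitz claim by at most $C\sqrt\eps\log^4(1/\eps)$.
\end{enumerate}

The proof builds a Brownian motion close to the noise of the market, going from
short dyadic intervals to long ones. When two intervals are merged, the variance
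error of the first is compensated in the second, which makes the total increment
exactly Gaussian. The path then has a law whose density with respect to Wiener
measure is close to one. By Gaussian isoperimetry, a small shift that fixes the
endpoint turns it into an exact Brownian motion. Since the endpoint is fixed, the
errors add up over the scales instead of multiplying.

\paragraph{Sections 1 and 2} review earlier work and state the main theorem.
\paragraph{Sections 3 and 4} prove it, first for the noise and then for the price
path.
\paragraph{Sections 5 to 7} contain the lower bound, the super-hedging result and
the examples.

\subsection*{Notation}
The horizon is $T=1$. For a path $x$ and an interval $I=[s,t]$ we write
$x(I):=x(t)-x(s)$ and $|I|:=t-s$.
\begin{description}
\item[$|\cdot|$] Euclidean norm of a vector, operator norm of a matrix;
\item[$\|\cdot\|_\infty$, $\|\cdot\|_p$] supremum norm of a path, $L^p$ norm of a
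random variable;
\item[$\|k\|_H$] Cameron--Martin norm $(\int|\dot k|^2)^{1/2}$, infinite if $k$ is
not absolutely continuous;
\item[$\Wass_p$] $p$-Wasserstein distance between laws on
$(C([0,1],\R^d),\|\cdot\|_\infty)$;
\item[$C^3_b$] bounded functions with bounded continuous derivatives up to order
three.
\end{description}

\section{Stability under mis-specified volatility: a survey}

\paragraph{Hedging.} The uncertain volatility model \cite{ALP,Lyons} imposes
pointwise bounds on the volatility. The comparison results of
\cite{EJS,Hobson,SS,Riga} rest on convexity. Mykland \cite{Mykland} hedges
conservatively under bounds on the cumulated variance. Adapted Wasserstein
distances \cite{BBBE} control hedging errors for general Lipschitz claims, but
they are not small when the volatility oscillates around its model value. For a
scalar martingale, the Dambis--Dubins--Schwarz time change does exploit such
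oscillations. It gives an error of order $\|A\|_\infty^{1/2}$, up to a logarithm.
For European options, expansions in a fast volatility factor are justified in
\cite{FPSS}.

\paragraph{Simulation.} The Euler scheme has strong order $1/2$, and weak order
one for smooth functions of the terminal value \cite{TT}. For Lipschitz
functionals of the whole path, Alfonsi, Jourdain and Kohatsu-Higa \cite{AJK}
obtained the rate $n^{-2/3+\eps}$ for scalar elliptic equations. Cl\'ement and
Gloter \cite{CG} reached $n^{-1}\log n$ for a scalar equation with linear
diffusion coefficient. Davie \cite{Davie} proved order one, by coupling, for a
Milstein-type scheme without L\'evy areas. We know of no order-one bound on path
space for the Euler scheme with a general diffusion coefficient.

\paragraph{Strong approximation.} Sums of independent variables with exponential
moments stay within $O(\log n)$ of a Brownian motion \cite{KMT,Zaitsev}.
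Comparable results exist for certain stationary sequences and Markov chains
\cite{BLW,MR}. For general martingales, the available rate is to our knowledge
that of the Skorokhod embedding \cite{Strassen67}, namely $n^{1/4}$ up to
logarithms.

\paragraph{Ingredients of the proof.} Coupling along dyadic intervals is the idea
of Koml\'os, Major and Tusn\'ady \cite{KMT}. Completing the bracket of a
martingale with independent Gaussian noise is a classical device in martingale
limit theorems \cite{Dvoretzky,Bolthausen}. Lemma~\ref{lem:bridge} is a variant of
Talagrand's transport inequality \cite{Talagrand}, which we derive from
\cite{Borell,Strassen65}. Couplings were combined with differential equations and
rough paths in \cite{Davie,FL}.

\section{The setting}

\begin{assumption}[The model]\label{ass:model}
The coefficients $b:\R^d\to\R^d$ and $\sigma:\R^d\to\R^{d\times m}$ belong to
$C_b^3$. The model is the law of the solution of
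\begin{equation}\label{eq:model}
X(t)=x_0+\int_0^tb(X(u))\,\ud u+\int_0^t\sigma(X(u))\,\ud W(u),
\end{equation}
where $W$ is an $m$-dimensional Brownian motion.
\end{assumption}

No ellipticity is required. The state may therefore contain the time and other
coordinates of finite variation.

\begin{assumption}[The market]\label{ass:market}
On a filtered probability space $(\Omega,\F,(\F_t),\PP)$ satisfying the usual
conditions,
\begin{equation}\label{eq:market}
Y(t)=x_0+\int_0^tb(Y(u))\,\ud u+\int_0^t\sigma(Y(u))\,\ud M(u)+D(t),
\end{equation}
where $M$ is a continuous $\R^m$-valued local martingale, $D$ is continuous and
adapted, and $M(0)=0$, $D(0)=0$.
\end{assumption}

If $\sigma$ is invertible, every continuous semimartingale starting at $x_0$ has
this form. The process $M$ is then the noise that the model infers from the
market, and $D$ is the error in the drift.

\begin{definition}
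The \emph{variance error} is the matrix-valued process $A(t):=[M](t)-t\,\Id$. For
$\delta>0$, we denote by $E_\delta$ the event that
\begin{equation}\label{eq:holder}
|A(t)-A(s)|\le\delta\sqrt{t-s}+\delta^2\qquad\text{for all }0\le s\le t\le1 .
\end{equation}
\end{definition}

\begin{theorem}[Robustness of the law]\label{thm:main}
Let Assumptions \ref{ass:model} and \ref{ass:market} hold, and let $p\ge2$ and
$0<\delta\le1/2$. On an extension of the probability space there is a process $X$
with the law of the model such that
\[
\Big\|\ind_{E_\delta}\,\|Y-X\|_\infty\Big\|_p
\le C\Big(\delta\log^{7/2}\frac1\delta+\big\|\,\|D\|_\infty\big\|_p\Big).
\]
The constant $C$ depends only on $p,d,m$ and the $C^3_b$ norms of $b$ and $\sigma$.
\end{theorem}

\begin{remark}
The process $X$ anticipates $Y$. The theorem therefore concerns claims with a
fixed maturity, and it makes no assertion about American options or about the
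error of the model's own delta hedge.
\end{remark}

\section{Coupling along the dyadic partitions}\label{sec:noise}

In this section and the next, $C$ denotes a constant as in
Theorem~\ref{thm:main}, which may change from line to line.

We first reduce to the case $E_\delta=\Omega$. Let $\tau$ be the infimum of the
times $t$ at which \eqref{eq:holder} fails for some $s\le t$, with $\tau=1$ if
there is none. Take an independent Brownian motion $W'$. Replace $M$ by
$M(\cdot\wedge\tau)+W'-W'(\cdot\wedge\tau)$, $D$ by $D(\cdot\wedge\tau)$, and $Y$
by the corresponding solution of \eqref{eq:market}. This replaces $A$ by
$A(\cdot\wedge\tau)$, which satisfies \eqref{eq:holder} everywhere, and it leaves
$Y$ unchanged on $E_\delta$.

Now $[M]$ is bounded, so
\begin{equation}\label{eq:moments}
\big\|\,\|Y-D-x_0\|_\infty\big\|_{2p}\le C .
\end{equation}
This proves the theorem for $\delta$ bounded away from zero. We assume from now on
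that $\delta$ is small.

Put $N:=8p\log(1/\delta)$, so that $e^{-N/(2p)}=\delta^4$. Let $K\ge1$ be a
constant depending only on $m$, to be fixed in the proof of
Proposition~\ref{prop:noise}. Choose a power of two $\ell_0$ with
\[
KN^2\delta\le\sqrt{\ell_0}\le2KN^2\delta .
\]
Set $\ell_j:=2^j\ell_0$, and let $L$ be the largest integer with $\ell_L\le1/N$.
Then $1\le L\le N$. A \emph{block of level $j$}, for $0\le j\le L$, is a dyadic
interval of length $\ell_j$. There are at most $2\delta^{-2}$ blocks, and each
satisfies
\begin{equation}\label{eq:block}
|A(I)|\le2\delta\sqrt{|I|}\le|I|/2 .
\end{equation}
Attach to each block $I$ a uniform random variable $U_I$. These variables are
independent of each other and of $\F_1$. Put
$\G_t:=\F_t\vee\sigma(U_I:I\subset[0,t])$. Then $M$ is a $(\G_t)$-martingale with
the same bracket.

\begin{lemma}[Completion of the bracket]\label{lem:complete}
Let $I=[s,t]$ be a block and $c$ a constant with $[M](I)\le c\,\Id$. Let $\Gamma$
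be a standard Gaussian vector independent of $\G_s\vee\F_t$. Then
$M(I)+(c\,\Id-[M](I))^{1/2}\Gamma$ has law $N(0,c\,\Id)$ and is independent of
$\G_s$.
\end{lemma}

\begin{proof}
After integrating out $\Gamma$, the conditional characteristic function given
$\G_s$ is
\[
e^{-c|\lambda|^2/2}\,
\EE\Big[\exp\big(i\lambda\cdot M(I)+\tfrac12\lambda\cdot[M](I)\lambda\big)\,\Big|\,\G_s\Big].
\]
The last exponential is the terminal value of a bounded martingale starting from
$1$.
\end{proof}

\begin{lemma}[Correction of a bridge]\label{lem:bridge}
Let $\gamma$ be the law of the $m$-dimensional Brownian bridge on an interval. Let
$\beta$ be a random path whose conditional law given a $\sigma$-algebra $\K$ has a
density $f$ with respect to $\gamma$. Let $U$ be uniform and independent of
$(\K,\beta)$, and let $0<\eps\le1/4$. Then there is a
$\K\vee\sigma(\beta,U)$-measurable path $\beta'$, of law $\gamma$ and independent
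of $\K$, such that
\[
\PP\big(\|\beta'-\beta\|_H>4\eps\big)\le\EE\int(|f-1|-\eps)^+\ud\gamma .
\]
\end{lemma}

\begin{proof}
First fix a probability density $f$, and put $\nu:=f\gamma$ and
$\eta:=\int(|f-1|-\eps)^+\ud\gamma$. Let $E$ be a closed set of paths. Integrating
$f-1$ over $E$, and then over its complement, gives
\[
\nu(E)\le\gamma(E)+\eps\min\{\gamma(E),1-\gamma(E)\}+\eta .
\]
Let $E^r$ be the set of paths within Cameron--Martin distance $r$ of $E$, and let
$\Nc$ be the standard normal distribution function. Borell's inequality
\cite{Borell} states that $\gamma(E^r)\ge\Nc(\Nc^{-1}(\gamma(E))+r)$. From
$\Nc'\ge\sqrt{2/\pi}\min\{\Nc,1-\Nc\}$ one obtains
\[
\Nc(a+r)-\Nc(a)\ge\frac r4\min\{\Nc(a),1-\Nc(a)\},\qquad a\in\R,\quad0\le r\le1 .
\]
Hence $\nu(E)\le\gamma(E^{4\eps})+\eta$ for every closed $E$.

The relation $\{\|\beta'-\beta\|_H\le4\eps\}$ is closed, because Cameron--Martin
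balls are compact in the supremum norm. By Strassen's theorem
\cite[Theorem 11]{Strassen65}, the last inequality implies that some coupling of
$\nu$ and $\gamma$ gives this relation probability at least $1-\eta$.

The pairs formed by $\nu$ and such a coupling make up a Borel set. By the
Jankov--von Neumann theorem we can therefore choose the coupling as a
$\K$-measurable function of the conditional law of $\beta$, up to a null set. Use
$U$ to sample $\beta'$ from this coupling given its first coordinate $\beta$. The
conditional law of $\beta'$ given $\K$ is then $\gamma$.
\end{proof}

In the next statement, a Brownian motion on $I=[s,t]$ starts from $0$ at time $s$.
If $I$ has positive level, $I^-$ and $I^+$ denote its left and right halves.

\begin{proposition}[Coupling of the noise]\label{prop:noise}
For each block $I=[s,t]$ there is a Brownian motion $B^I$ on $I$, which is
$\G_t$-measurable and independent of $\G_s$, with the following properties.
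\begin{enumerate}[(i)]
\item The residual $r_I:=M(I)-B^I(t)$ satisfies $\EE[r_I\mid\G_s]=0$ and, with $C$
independent of $q$,
\[
\EE\big[|r_I|^q\mid\G_s\big]^{1/q}\le C\sqrt q\,N\delta,\qquad q\ge2 .
\]
\item If $I$ has positive level and $\bar B^I$ is the concatenation of $B^{I^-}$
and $B^{I^+}$, then
\[
\PP\Big(\|B^I-\bar B^I\|_H>\frac{CN^2\delta}{\sqrt{|I|}}\Big)\le Ce^{-N}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by induction on the level. Among the auxiliary variables, $B^I$ will
involve only the $U_J$ with $J\subset I$ or $J\subset[0,s]$. The constants
$c,c_0,c_1,c_2$ depend only on $m$, and not on $K$. The identity
$\EE[r_I\mid\G_s]=0$ is automatic once $B^I$ is a Brownian motion independent of
$\G_s$.

\smallskip
\emph{Level $0$.} Put $a:=2\delta\sqrt{\ell_0}\le4KN^2\delta^2$. Use $U_I$ to
generate a standard Gaussian vector $\Gamma$ and an independent Brownian bridge on
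$I$. By \eqref{eq:block} and Lemma~\ref{lem:complete},
\[
G:=(1+a/\ell_0)^{-1/2}\big(M(I)+(a\,\Id-A(I))^{1/2}\Gamma\big)
\]
has law $N(0,\ell_0\Id)$ and is independent of $\G_s$. Let $B^I$ be the sum of the
bridge and the linear path from $0$ to $G$. Then
$|r_I|\le\delta|G|/\sqrt{\ell_0}+\sqrt{2a}\,|\Gamma|$. So the conditional $L^q$
norm of $r_I$ is at most $c\sqrt{qK}\,N\delta$.

\smallskip
\emph{Positive level: the endpoint.} Let $I^-=[s,u]$, $I^+=[u,t]$ and
$\ell=|I^\pm|$. Write $B^\pm$ and $r_\pm$ for the objects attached to $I^\pm$, and
$G_+:=B^+(t)$. Set
\[
R:=\big(\Id-A(I^-)/\ell\big)^{1/2},\qquad\zeta:=r_-+RG_+ .
\]
Let $\tilde B$ be the sum of $\bar B^I$ and the path that vanishes on $I^-$ and
goes linearly from $0$ to $\zeta-G_+$ on $I^+$. Its endpoint is
\[
G:=M(I^-)+RG_+=M(I^-)+\big(2\ell\,\Id-[M](I^-)\big)^{1/2}\,\frac{G_+}{\sqrt\ell}.
\]
Since $G_+$ is independent of $\G_u$, Lemma~\ref{lem:complete} shows that $G$ has
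law $N(0,2\ell\,\Id)$ and is independent of $\G_s$.

We shall take $B^I(t)=G$. Then $r_I=r_++(\Id-R)G_+$, and
$|\Id-R|\le2\delta/\sqrt\ell$ by \eqref{eq:block}. Each level thus adds at most
$c\sqrt q\,\delta$ to the bound on the conditional $L^q$ norm of the residual. As
$L\le N$, this norm stays below $c_0\sqrt{qK}\,N\delta$ at all levels. This is
(i). Markov's inequality with $q=N$ also gives
\begin{equation}\label{eq:rho}
\PP(|r_-|>\rho)\le e^{-N},\qquad\rho:=e\,c_0\sqrt K\,N^{3/2}\delta .
\end{equation}

\smallskip
\emph{Positive level: the density.} Given $\G_u$, the path $\tilde B-\tilde B(u)$
on $I^+$ is the sum of a Brownian bridge and an independent linear path. The
endpoint $\zeta$ of the latter has law $N(r_-,\ell\,\Id-A(I^-))$. Let $g$ be the
density of this law with respect to $N(0,\ell\,\Id)$. Given $\G_s$, the path $B^-$
is a Brownian motion. Hence the conditional law of $\tilde B$ given $\G_s$ has the
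density
\[
f(w)=\EE\big[g(z)\,\big|\,\G_s,\ B^-=w|_{I^-}\big]\Big|_{z=w(I^+)}
\]
with respect to Wiener measure $\mu$ on $I$. By Jensen's inequality, for any
$\eps>0$,
\begin{equation}\label{eq:jensen}
\EE\int(|f-1|-\eps)^+\ud\mu\le\EE\int(|g-1|-\eps)^+\,\ud N(0,\ell\,\Id).
\end{equation}

Suppose that $|r_-|\le\rho$, and note that $\rho\le\sqrt\ell$ for small $\delta$.
The Gaussian formula and \eqref{eq:block} give
\[
|\log g(z)|\le c\,\frac{\delta}{\sqrt\ell}\Big(1+\frac{|z|^2}\ell\Big)
+c\,\frac{\rho}{\sqrt\ell}\Big(1+\frac{|z|}{\sqrt\ell}\Big).
\]
For a suitable $c_1$, both Gaussian laws give mass at most $e^{-N}$ to
$\{|z|>c_1\sqrt{N\ell}\}$. Outside this set we have $|\log g|\le\eps/2$, where
\[
\eps:=\frac{c_2\sqrt K\,N^2\delta}{\sqrt\ell}\le\frac{c_2}{\sqrt K}.
\]
We now fix $K\ge16c_2^2$. Then $\eps\le1/4$, and $|g-1|\le\eps$ outside the same
set. So the inner integral on the right of \eqref{eq:jensen} is at most $2e^{-N}$
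when $|r_-|\le\rho$. It is always at most $2$. By \eqref{eq:rho}, both sides of
\eqref{eq:jensen} are at most $4e^{-N}$.

\smallskip
\emph{Positive level: the bridge.} Write $\tilde B$ as the sum of the linear path
from $0$ to $G$ and a bridge $\beta$. Under $\mu$, the endpoint and the bridge are
independent. Moreover $G$ has, given $\G_s$, exactly the law of the endpoint under
$\mu$. Therefore $f$, read as a function of the bridge with the endpoint fixed at
$G$, is the conditional density of $\beta$ given $\K:=\G_s\vee\sigma(G)$. For this
density, the error term in Lemma~\ref{lem:bridge} equals the left side of
\eqref{eq:jensen}.

Apply that lemma with $U=U_I$, and let $B^I$ be $\tilde B$ with $\beta$ replaced
by $\beta'$. Since $\beta'$ is independent of $\G_s\vee\sigma(G)$, the path $B^I$
is a Brownian motion independent of $\G_s$. We have
$\|B^I-\tilde B\|_H\le4\eps$ outside an event of probability $4e^{-N}$. Finally,
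\[
\|\tilde B-\bar B^I\|_H=\frac{|r_-+(R-\Id)G_+|}{\sqrt\ell}
\le\frac{CN^{3/2}\delta}{\sqrt\ell}
\]
outside an event of probability $2e^{-N}$. This proves (ii).
\end{proof}

\section{From the noise to the price path}\label{sec:price}

The shifts in Proposition~\ref{prop:noise}(ii) are not adapted. We therefore use a
pathwise estimate inside each block, and martingale cancellation between blocks.

We need the following facts on rough paths $\mathbf Z=(Z,\mathbb Z)$ on $[0,1]$,
with H\"older exponent $\alpha=2/5$.
\begin{enumerate}[(a)]
\item Let $V\in C^3_b$. On each set where $\|Z\|_\alpha+\|\mathbb Z\|_{2\alpha}$
is bounded, the solution of $\ud\xi=V(\xi)\,\ud\mathbf Z$ is a Lipschitz function
of $(\xi(0),\mathbf Z)$ in the supremum norm. Here the distance between drivers is
$\|Z-Z'\|_\alpha+\|\mathbb Z-\mathbb Z'\|_{2\alpha}$. The constant depends only on
the bound and on $\|V\|_{C_b^3}$ \cite[Theorem 8.5]{FH}.
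\item If the driver is a Brownian motion with its It\^o iterated integrals, this
solution is almost surely the It\^o solution \cite[Theorem 9.1]{FH}.
\item For this driver, $\|Z\|_\alpha+\|\mathbb Z\|_{2\alpha}^{1/2}$ has Gaussian
tails \cite[Chapter 13]{FV}.
\end{enumerate}

For a Brownian motion $B$ on a block $I=[s,t]$, let $\Phi^B(u,x)$, $u\in I$, be
the solution of \eqref{eq:model} driven by $B$ and started from $x$ at time $s$.
We take the rough path solution, which is defined for all $x$ at once. Call $B$
\emph{regular} if the norm in (c) of its Brownian rescaling to $[0,1]$ is at most
$C_0\sqrt N$. We fix $C_0$ so that this fails with probability at most $e^{-N}$.

\begin{lemma}[Pathwise stability on a block]\label{lem:path}
Let $B$ and $B'$ be Brownian motions on a block $I=[s,t]$ of length $\ell$, with
an arbitrary joint law, and let $k:=B'-B$. Almost surely on the event that both
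are regular and $\|k\|_H<\infty$, for all $x,x'$,
\begin{align}
\sup_{u\in I}|\Phi^{B'}(u,x')-\Phi^B(u,x)|&\le C\big(|x'-x|+\sqrt\ell\,\|k\|_H\big),
\label{eq:path1}\\
|\Phi^{B'}(t,x)-\Phi^B(t,x)-\sigma(x)k(t)|&\le C\sqrt N\,\ell\,\|k\|_H .
\label{eq:path2}
\end{align}
\end{lemma}

\begin{proof}
Let $\kappa:=\sqrt{N\ell}\le1$, $V:=(b,\sigma)$ and
$Z(v):=\kappa^{-1}(\ell v,B(s+\ell v))$ for $v\in[0,1]$. Define $Z'$ in the same
way from $B'$. By regularity, the lifts $\mathbf Z$ and $\mathbf Z'$ have norm at
most $C$.

The iterated It\^o integrals of $B$ and $B'$ between dyadic times are almost sure
limits of Riemann sums. Their difference over $[u,u']$ is therefore
\[
\int_u^{u'}(B(v)-B(u))\otimes\ud k(v)+\int_u^{u'}\ud k(v)\otimes(B'(u')-B'(v)).
\]
By continuity this holds for all $u\le u'$. The variation of $k$ on $[u,u']$ is at
most $\|k\|_H\sqrt{u'-u}$. Hence the distance between $\mathbf Z$ and $\mathbf Z'$
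is at most $C\|k\|_H/\sqrt N$.

Write $\Phi^B(s+\ell v,x)=x+\kappa\xi(v)$, so that
$\ud\xi=V(x+\kappa\xi)\,\ud\mathbf Z$. The field $V(x+\kappa\,\cdot)$ is bounded in
$C^3_b$, uniformly in $x$ and $\kappa$. Fact (a) gives \eqref{eq:path1}. Comparison
with the zero driver also gives $\|\xi\|_\infty\le C$.

Let $\chi$ be a smooth cutoff equal to one on a neighbourhood of that ball, and add
the equation
\[
\ud\vartheta=\chi(\xi)\,\kappa^{-1}\big(V(x+\kappa\xi)-V(x)\big)\,\ud\mathbf Z,
\qquad\vartheta(0)=0 .
\]
The vector field of the pair $(\xi,\vartheta)$ is again uniformly bounded in
$C^3_b$, and
\[
\Phi^B(t,x)=x+\ell\,b(x)+\sigma(x)B(t)+\kappa^2\vartheta(1).
\]
Fact (a) applied to the pair bounds the left side of \eqref{eq:path2} by
$C\kappa^2\|k\|_H/\sqrt N$.
\end{proof}

For a block $I=[s,t]$, write $\Phi^I:=\Phi^{B^I}$ and
\[
\Psi^I(x):=\Phi^I(t,x)+\sigma(x)r_I .
\]
For each level $j$, define a process $X^j$ by $X^j(0)=x_0$ and, on each block
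$I=[s,t]$ of that level,
\[
X^j(u):=\Phi^I(u,X^j(s))\quad\text{for }s\le u<t,\qquad X^j(t):=\Psi^I(X^j(s)).
\]
We shall compare $Y$ with $X^0$, each $X^j$ with $X^{j+1}$, and $X^L$ with the
model.

Since $B^I$ is independent of $\G_s$, the usual estimates for It\^o equations
apply conditionally. For $\G_s$-measurable $x,x'$, the variable
$\Delta:=\Phi^I(t,x)-\Phi^I(t,x')-(x-x')$ satisfies
\begin{equation}\label{eq:flow}
\EE[|\Delta|^p\mid\G_s]^{1/p}\le C\sqrt{|I|}\,|x-x'|,\qquad
\big|\EE[\Delta\mid\G_s]\big|\le C|I|\,|x-x'| .
\end{equation}
The same bounds hold with $\Psi^I$ in place of $\Phi^I(t,\cdot)$, by
Proposition~\ref{prop:noise}(i) and because $N\delta\le\sqrt{|I|}$.

\begin{lemma}[Stability along a partition]\label{lem:grid}
Let $I_i=[s_i,s_{i+1}]$ be the blocks of level $j$. Let $\xi_i\in L^p$ be
$\G_{s_i}$-measurable, with $\xi_0=x_0$, and put
$e_i:=\xi_{i+1}-\Psi^{I_i}(\xi_i)$. Then
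\[
\Big\|\max_i|\xi_i-X^j(s_i)|\Big\|_p\le C\,\Big\|\max_i\Big|\sum_{k<i}e_k\Big|\Big\|_p .
\]
The right side is at most $C\theta$ if, for all $i$,
$\|e_i\|_p\le\theta\sqrt{\ell_j}$ and
$\|\EE[e_i\mid\G_{s_i}]\|_p\le\theta\ell_j$.
\end{lemma}

\begin{proof}
Let $a_i:=\|\max_{k\le i}|\xi_k-X^j(s_k)|\|_p$, and let $a$ be the norm on the
right side. Split each term $\Psi^{I_k}(x)-\Psi^{I_k}(x')-(x-x')$, taken at
$x=\xi_k$ and $x'=X^j(s_k)$, into its conditional mean and a martingale
difference. By \eqref{eq:flow} and the inequalities of Burkholder and Minkowski,
\[
a_i\le a+C\ell_j\sum_{k<i}a_k+C\Big(\ell_j\sum_{k<i}a_k^2\Big)^{1/2}.
\]
Squaring and applying Gronwall's lemma gives $a_i\le Ca$. The last assertion
follows from the same splitting of the $e_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Omega_0$ be the event on which, for every block, $B^I$ and $\bar B^I$ are
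regular, $|r_I|\le CN^{3/2}\delta$, and
$\|B^I-\bar B^I\|_H\le CN^2\delta/\sqrt{|I|}$. By Proposition~\ref{prop:noise},
\begin{equation}\label{eq:bad}
\PP(\Omega_0^c)^{1/(2p)}\le C(\delta^{-2}e^{-N})^{1/(2p)}\le C\delta^3 .
\end{equation}
Put $D^*:=\|\,\|D\|_\infty\|_p$, which we may assume finite.

\smallskip
\emph{Step 1: the market and level $0$.} For a block $I=[s,t]$ of level $0$, write
$\varphi(u):=\Phi^I(u,Y(s))$. Then
\begin{align*}
Y(t)-\Psi^I(Y(s))={}&D(I)+\int_I\big(b(Y)-b(\varphi)\big)\ud u\\
&+\int_I\big(\sigma(Y)-\sigma(Y(s))\big)\ud M
-\int_I\big(\sigma(\varphi)-\sigma(Y(s))\big)\ud B^I .
\end{align*}
Since $|[M](I)|\le2\ell_0$, the oscillations of $Y$ and $\varphi$ on $I$ have
$L^p$ norm at most $\theta:=C(\sqrt{\ell_0}+D^*)$. So the Lebesgue integral has
norm at most $C\theta\ell_0$. The two stochastic integrals have norm at most
$C\theta\sqrt{\ell_0}$ and are centred given $\G_s$. The terms $D(I)$ telescope.
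By Lemma~\ref{lem:grid}, the maximum of $|Y-X^0|$ over the grid of level $0$ has
norm at most $C\theta$.

On each block, the martingale parts of $Y$ and $X^0$ have brackets bounded by
$C\ell_0$. Their oscillations therefore have Gaussian tails, and the maximum over
the blocks has norm at most $C\sqrt{N\ell_0}$. Thus
\begin{equation}\label{eq:step1}
\big\|\,\|Y-X^0\|_\infty\big\|_p\le C\big(N^{5/2}\delta+D^*\big).
\end{equation}

\emph{Step 2: consecutive levels.} Let $I=[s,t]$ have level $j+1$, length $\ell$
and midpoint $u$. Put
\[
x:=X^j(s),\qquad y:=\Phi^{I^-}(u,x),\qquad z:=y+\sigma(x)r_{I^-},\qquad
k:=B^I-\bar B^I .
\]
The flow property gives $\Phi^{\bar B^I}(t,x)=\Phi^{I^+}(t,y)$, and by definition
$r_I=r_{I^-}+r_{I^+}-k(t)$. Therefore $X^j(t)-\Psi^I(x)=e'+e''-e'''$, where
\begin{align*}
e'&:=\Phi^{I^+}(t,z)-\Phi^{I^+}(t,y)-(z-y),\\
e''&:=\big(\sigma(z)-\sigma(x)\big)r_{I^+},\\
e'''&:=\Phi^{B^I}(t,x)-\Phi^{\bar B^I}(t,x)-\sigma(x)k(t).
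\end{align*}
We estimate these terms in turn.
\begin{itemize}
\item By \eqref{eq:flow} on $I^+$, we have $\|e'\|_p\le CN\delta\sqrt\ell$ and
$\|\EE[e'\mid\G_s]\|_p\le CN\delta\,\ell$.
\item The term $e''$ is centred given $\G_u$. As $\|z-x\|_p\le C\sqrt\ell$,
Proposition~\ref{prop:noise}(i) gives $\|e''\|_p\le CN\delta\sqrt\ell$.
\item Both $B^I$ and $\bar B^I$ are Brownian motions independent of $\G_s$. Hence
$\EE[e'''\mid\G_s]=0$ and $\|e'''\|_{2p}\le C$. On $\Omega_0$, \eqref{eq:path2}
gives $|e'''|\le CN^{5/2}\delta\sqrt\ell$. With \eqref{eq:bad} and
$\delta\le\sqrt\ell$, we obtain $\|e'''\|_p\le CN^{5/2}\delta\sqrt\ell$.
\end{itemize}
By Lemma~\ref{lem:grid}, the maximum of $|X^j-X^{j+1}|$ over the grid of level
$j+1$ has norm at most $CN^{5/2}\delta$.

Now work on $\Omega_0$. On $[s,t)$, the path $X^j$ differs from
$\Phi^{\bar B^I}(\cdot,x)$ by at most $C|r_{I^-}|$, by \eqref{eq:path1} on $I^+$.
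By \eqref{eq:path1} on $I$, the latter path differs from $X^{j+1}$ by at most
$C(|x-X^{j+1}(s)|+N^2\delta)$. Hence
\begin{equation}\label{eq:step2}
\big\|\ind_{\Omega_0}\|X^j-X^{j+1}\|_\infty\big\|_p\le CN^{5/2}\delta .
\end{equation}

\emph{Step 3: level $L$ and the model.} The concatenation of the $B^I$ of level
$L$ is a Brownian motion $W$ on $[0,1]$. Let $X$ solve \eqref{eq:model} with this
$W$. On a block of level $L$ we have $X(t)-\Psi^I(X(s))=-\sigma(X(s))r_I$. This
variable is centred given $\G_s$. Since $\ell_L>1/(2N)$, its norm is at most
$CN\delta\le CN^{3/2}\delta\sqrt{\ell_L}$. Lemma~\ref{lem:grid} and
\eqref{eq:path1} give
\begin{equation}\label{eq:step3}
\big\|\ind_{\Omega_0}\|X^L-X\|_\infty\big\|_p\le CN^{3/2}\delta .
\end{equation}

We add \eqref{eq:step1}, \eqref{eq:step3} and the $L\le N$ estimates
\eqref{eq:step2}. This bounds $\|\ind_{\Omega_0}\|Y-X\|_\infty\|_p$ by
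$C(N^{7/2}\delta+D^*)$. By \eqref{eq:moments}, \eqref{eq:bad} and H\"older's
inequality, the complement of $\Omega_0$ contributes at most $C\delta^3+D^*$.
\end{proof}

\section{Optimality of the H\"older condition}

The theorem determines, up to logarithms, the effect of a variance error measured
in any H\"older norm of exponent at most $1/2$.

\begin{proposition}\label{prop:sharp}
Let $0\le\beta\le1/2$. Let $w(\eps)$ be the supremum of $\Wass_1(M,W)$ over all
continuous real martingales $M$ starting from $0$ whose variance error satisfies
$|A(t)-A(s)|\le\eps(t-s)^\beta$ for all $s<t$. Put
$\delta:=\eps^{1/(2-2\beta)}$. There are $c,C>0$ such that, for small $\eps$,
\[
c\,\delta\log^{1/2}\frac1\delta\le w(\eps)\le C\,\delta\log^{7/2}\frac1\delta .
\]
\end{proposition}

\begin{proof}
For $u>0$ we have
$\eps u^\beta=(\delta\sqrt u)^{2\beta}(\delta^2)^{1-2\beta}\le\delta\sqrt u+\delta^2$.
So the upper bound follows from Theorem~\ref{thm:main} with $b=0$, $\sigma=1$ and
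$D=0$.

For the lower bound, let $M$ have volatility $0$ and $\sqrt2$ alternately on
consecutive intervals of length $\delta^2$. Then
$|A(t)-A(s)|\le\min\{t-s,\delta^2\}\le\eps(t-s)^\beta$. Let
$H(\omega):=\frac12\max_I|\omega(I)|$, the maximum being over the intervals of
zero volatility. This functional is $1$-Lipschitz and $H(M)=0$. On the other hand,
$2H(W)$ is the largest absolute value of about $1/(2\delta^2)$ independent centred
Gaussian variables of variance $\delta^2$. Hence
$\EE H(W)\ge c\,\delta\log^{1/2}(1/\delta)$.
\end{proof}

\begin{remark}
For $\beta<1/2$, the price error can thus be polynomially larger than $\eps$. For
$1/2<\beta\le1$ there is no gain beyond the order $\eps$, as the constant variance
$1+\eps$ shows. We do not know the exact power of the logarithm.
\end{remark}

\section{Pricing and pathwise super-hedging}\label{sec:hedge}

We return to one asset, with the local volatility model
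\[
\ud S=S\,v(\log S)\,\ud W,\qquad S(0)=s_0>0,\qquad v\in C^3_b(\R),\quad\inf v>0 .
\]
Following \cite{BKN}, we compute the quadratic variation $[\omega]$ of a
continuous path as a uniform limit along the times at which the path has moved by
$2^{-n}$. Under every semimartingale law it agrees almost surely with the bracket.

\begin{definition}
The scenario set $U_\delta$ consists of the positive continuous paths $\omega$
that start at $s_0$, have a quadratic variation, and for which
\[
A(t,\omega):=\int_0^t\frac{\ud[\omega](u)}{\omega(u)^2\,v(\log\omega(u))^2}-t
\]
satisfies \eqref{eq:holder}.
\end{definition}

Let $\Xi$ be the set of paths with quadratic variation for which $\omega$ and
$[\omega]$ are H\"older continuous with some exponent. Consider the terminal
wealths of the simple self-financing strategies with initial capital $\lambda$
whose wealth stays non-negative on $\Xi$. Let $\mathcal V_\lambda$ be the smallest
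class of functions that contains them and is closed under pointwise lower limits
of sequences. Bartl, Kupper and Neufeld \cite[Section 2.2]{BKN} proved that, for
every Borel $\xi\ge0$,
\begin{equation}\label{eq:duality}
\inf\{\lambda:\ V\ge\xi\text{ on }\Xi\text{ for some }V\in\mathcal V_\lambda\}
=\sup_\QQ\EE^\QQ[\xi],
\end{equation}
where $\QQ$ ranges over the local martingale laws carried by $\Xi$.

\begin{proposition}[Robust price of a Lipschitz claim]\label{prop:hedge}
There is a constant $C$, depending only on $v$ and $s_0$, such that the following
holds for $0<\delta\le1/2$ and every payoff $H$ that is $1$-Lipschitz in the
supremum norm.
\begin{enumerate}[(i)]
\item Every local martingale law $\QQ$ with $\QQ(U_\delta)=1$ satisfies
\[
\big|\EE^\QQ[H]-\EE[H(S)]\big|\le C\delta\log^{7/2}(1/\delta).
\]
\item If $H\ge0$ and $\lambda=\EE[H(S)]+C\delta\log^{7/2}(1/\delta)$, there is
$V\in\mathcal V_\lambda$ such that $V(\omega)\ge H(\omega)$ for every
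$\omega\in U_\delta\cap\Xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Put $Y:=\log\omega$ and $M:=\int\ud\omega/(\omega\,v(Y))$. By It\^o's formula,
$Y$ satisfies \eqref{eq:market} with $\sigma=v$, $b=-v^2/2$ and
$D=\int b(Y)\,\ud A$. We claim that, for every $p\ge2$,
\begin{equation}\label{eq:D}
\big\|\,\|D\|_\infty\big\|_p\le C_p\,\delta\log(1/\delta).
\end{equation}

On an interval $I$ with $|I|\ge\delta^2$ we have $\osc_IA\le2\delta\sqrt{|I|}$,
and so $[M](I)\le3|I|$. Hence $A$ has variation at most $4|I|$ on $I$, and
$\|\osc_IY\|_p\le C_p\sqrt{|I|}$. Let $J$ be the largest integer with
$2^{-J}\ge\delta^2$. Define $D^j$ like $D$, with $Y$ frozen at the left endpoint
of each dyadic interval of length $2^{-j}$. Then $\|D^0\|_\infty\le C\delta$ and,
for $j<J$,
\[
\|D^{j+1}-D^j\|_\infty\le C\sum_{|I|=2^{-j}}\osc_IY\,\osc_IA,\qquad
\|D-D^J\|_\infty\le C\sum_{|I|=2^{-J}}|I|\osc_IY .
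\]
Each right side has $L^p$ norm at most $C_p\delta$. This proves \eqref{eq:D}.

Theorem~\ref{thm:main} with $p=2$ now couples $Y$ with a copy $X$ of $\log S$. We
have
\[
\|e^Y-e^X\|_\infty\le\|Y-X\|_\infty\big(e^{\max Y}+e^{\max X}\big).
\]
The last factor is bounded in $L^2$, since $v$ and $[M]$ are bounded. The
Cauchy--Schwarz inequality gives (i).

(ii) Let $\QQ$ be a local martingale law. By conditioning we may suppose that
$\omega(0)=s_0$. Follow $\omega$ until \eqref{eq:holder} first fails or $\omega$
reaches $1/n$, and then continue with the model dynamics, driven by an independent
Brownian motion. The resulting local martingale has its paths in $U_\delta$, and
it coincides with $\omega$ on $U_\delta\cap\{\min\omega>1/n\}$. By (i) and
monotone convergence,
\[
\EE^\QQ[H\ind_{U_\delta}]\le\EE[H(S)]+C\delta\log^{7/2}(1/\delta).
\]
Apply \eqref{eq:duality} to $\xi=H\ind_{U_\delta}$ and enlarge $C$.
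\end{proof}

This covers Asian, lookback and drawdown options, and discretely monitored
Lipschitz claims with a constant independent of the number of dates.

\begin{remark}[Barrier options]
Consider a payoff $H_1(\log\omega)\ind_{\{H_2(\log\omega)<a\}}$, where $H_1$ is
bounded and $H_1,H_2$ are Lipschitz. The up-and-out call has this form. Suppose
that $H_2(\log S)$ has a bounded density near $a$. Under the coupling above, the
two indicators differ with probability at most
$Cu+\PP(\|Y-X\|_\infty>u)$ for small $u$. Take $u=\delta^{1-\eps}$ and apply
Theorem~\ref{thm:main} with $p$ large. The estimate in (i) then holds with
$C_\eps\delta^{1-\eps}$ on the right, for every $\eps>0$.
\end{remark}

\section{Examples}

In the first two examples $h:=1/n$, and $\underline u$ denotes the last grid point
$ih\le u$. The constants may now depend on all the data, but not on $n$.

\subsection{The Euler scheme}

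The continuous Euler scheme is defined by $X_n(0)=x_0$ and
\[
\ud X_n(u)=b(X_n(\underline u))\,\ud u+\sigma(X_n(\underline u))\,\ud W(u).
\]
Write $\sigma_1,\dots,\sigma_m$ for the columns of $\sigma$.

\begin{corollary}\label{cor:euler}
Under Assumption~\ref{ass:model}, suppose that
\begin{equation}\label{eq:range}
(\nabla\sigma_k)\sigma_j=\sum_a\Lambda^a_{jk}\,\sigma_a
\end{equation}
for bounded Borel functions $\Lambda^a_{jk}$. This holds whenever $d=m=1$, and
whenever $\sigma\sigma^\top$ is uniformly elliptic. Then, for every $p<\infty$ and
$n\ge2$,
\[
\Wass_p(X_n,X)\le C_p\,\frac{\log^{9/2}n}{n}.
\]
\end{corollary}

\begin{proof}
In the scalar case take $\Lambda=\sigma'$. In the elliptic case take
$\Lambda_{jk}=\sigma^\top(\sigma\sigma^\top)^{-1}(\nabla\sigma_k)\sigma_j$. We may
assume that $p\ge2$ and that $n$ is large.

Put $Y:=X_n$, $\Delta W(u):=W(u)-W(\underline u)$ and
\[
\Theta^{ak}(u):=\sum_j\Lambda^a_{jk}(Y(\underline u))\,\Delta W^j(u),\qquad
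M:=\int(\Id-\Theta)\,\ud W .
\]
Below, $O(h)$ is meant in every $L^q$. By Taylor's formula and \eqref{eq:range},
$\sigma(Y(u))=\sigma(Y(\underline u))(\Id+\Theta(u))+O(h)$. Hence
$\sigma(Y(u))(\Id-\Theta(u))=\sigma(Y(\underline u))+O(h)$. So $Y$ satisfies
\eqref{eq:market} with
\[
D(t)=-\int_0^t(\nabla b\,\sigma)(Y(\underline u))\,\Delta W(u)\,\ud u
+\int_0^tO(h)\,\ud u+\int_0^tO(h)\,\ud W(u).
\]
On the grid, the first integral is a martingale with $n$ increments of order
$h^{3/2}$. Its largest oscillation within a step has $L^p$ norm at most
$Cn^{1/p}h^{3/2}$. Therefore $\|\,\|D\|_\infty\|_p\le Ch$.

Next, $A=\int(\Theta\Theta^\top-\Theta-\Theta^\top)\,\ud u$. The integral of an
entry of $\Theta$ over one step is, given the past, centred Gaussian with variance
at most $Ch^3$. By union bounds, outside an event of probability $n^{-2p}$ we have
\[
\|\Theta\|_\infty\le C\sqrt{h\log n},\qquad
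\Big|\int_s^t\Theta\,\ud u\Big|\le Ch\sqrt{(t-s)\log n}
\quad\text{for all grid points }s<t .
\]
The first bound handles incomplete steps and the term $\Theta\Theta^\top$. It
follows that \eqref{eq:holder} holds with $\delta=Ch\log n$. We apply
Theorem~\ref{thm:main}. The exceptional event contributes $O(h)$, because $Y$ and
$X$ have bounded moments.
\end{proof}

The order one cannot be improved, since the terminal value alone has in general a
weak error of that order \cite{TT}.

\subsection{Trees and martingale approximation}

Let $\xi_1,\dots,\xi_n$ be $\R^m$-valued martingale differences, bounded by a
constant, whose conditional covariance is the identity. They need not be
independent, stationary or Markovian. Let $Y_n$ be the linear interpolation, at
the times $ih$, of
\[
y_0=x_0,\qquad y_{i+1}=y_i+h\,b(y_i)+\sqrt h\,\sigma(y_i)\,\xi_{i+1}.
\]

\begin{corollary}\label{cor:tree}
Under Assumption~\ref{ass:model}, $\Wass_p(Y_n,X)\le C_p\,n^{-1/2}\log^4n$ for
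every $p<\infty$ and $n\ge2$. In particular, on a suitable space there is a
Brownian motion $W$ such that
\[
\Big\|\max_{k\le n}\big|\xi_1+\dots+\xi_k-W(k)\big|\Big\|_p\le C_p\log^4n .
\]
\end{corollary}

\begin{proof}
Realize $\xi_{i+1}$ as a measurable function of $\xi_1,\dots,\xi_i$ and of the
increments of a Brownian motion on the step $[ih,(i+1)h]$. In the filtration of
this Brownian motion, $M(t):=\sqrt h\,\EE[\sum_i\xi_i\mid\F_t]$ is a continuous
martingale. It oscillates by at most $C\sqrt h$ on each step.

Let $Y$ solve
$\ud Y(u)=b(Y(\underline u))\,\ud u+\sigma(Y(\underline u))\,\ud M(u)$ with
$Y(0)=x_0$. Then $\|Y-Y_n\|_\infty\le C\sqrt h$ and
$|Y(u)-Y(\underline u)|\le C\sqrt h$.

For a step $I$, the matrix $[M](I)/h$ is the bracket of a bounded martingale. It
therefore has a bounded conditional exponential moment, by the energy
inequalities, and its conditional mean is $\Id$. This has two consequences. First,
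$[M](1)$ has bounded moments, so \eqref{eq:market} holds with
$\|\,\|D\|_\infty\|_p\le C\sqrt h$. Second, Bernstein's inequality for martingales
and a union bound give
\[
|A(t)-A(s)|\le C\sqrt{h(t-s)\log n}+Ch\log n\qquad\text{for all }s<t,
\]
outside an event of probability $n^{-2p}$. Apply Theorem~\ref{thm:main} with
$\delta=C\sqrt{h\log n}$. The second assertion is the case $b=0$, $\sigma=\Id$,
after rescaling.
\end{proof}

\subsection{Fast mean-reverting volatility}

In the setting of Section~\ref{sec:hedge}, suppose that the market follows
\[
\ud S_\eps=S_\eps\,v(\log S_\eps)\sqrt{1+f(Z)}\;\ud W,\qquad
\ud Z=-\frac Z\eps\,\ud t+\sqrt{\frac2\eps}\;\ud W',\qquad S_\eps(0)=s_0 .
\]
Here $Z$ is stationary, and $W,W'$ are Brownian motions in a common filtration
with arbitrary correlation. The function $f\ge-1$ is bounded, Lipschitz and
centred under the standard Gaussian law.

\begin{corollary}
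For $0<\eps\le1/2$ and every $1$-Lipschitz payoff $H$,
\[
\big|\EE[H(S_\eps)]-\EE[H(S)]\big|\le C\sqrt\eps\,\log^4(1/\eps).
\]
\end{corollary}

\begin{proof}
We may assume that $\eps$ is small. We have $A=\int f(Z)\,\ud u$. Let $(P_t)$ be
the Ornstein--Uhlenbeck semigroup. The function $\chi:=\int_0^\infty P_tf\,\ud t$
is Lipschitz and solves $\chi''(z)-z\chi'(z)=-f(z)$. By It\^o's formula,
\[
A(t)-A(s)=\eps\big(\chi(Z(s))-\chi(Z(t))\big)+\sqrt{2\eps}\int_s^t\chi'(Z)\,\ud W' .
\]
Apply Gaussian tail bounds on a grid of mesh $\eps$, and use the boundedness of
$f$ between grid points. This gives \eqref{eq:holder} with
$\delta=C\sqrt{\eps\log(1/\eps)}$, outside an event of probability $\eps^2$.

Switch to the model dynamics when \eqref{eq:holder} first fails. Both processes
have bounded volatility, so this changes the expected payoff by $O(\eps)$.
Proposition~\ref{prop:hedge}(i) applies to the modified process.
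\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AJK} A.~Alfonsi, B.~Jourdain and A.~Kohatsu-Higa. Pathwise optimal
transport bounds between a one-dimensional diffusion and its Euler scheme.
\emph{Ann. Appl. Probab.} 24, 2014.

\bibitem{ALP} M.~Avellaneda, A.~Levy and A.~Par\'as. Pricing and hedging
derivative securities in markets with uncertain volatilities. \emph{Appl. Math.
Finance} 2, 1995.

\bibitem{BBBE} J.~Backhoff-Veraguas, D.~Bartl, M.~Beiglb\"ock and M.~Eder. Adapted
Wasserstein distances and stability in mathematical finance. \emph{Finance Stoch.}
24, 2020.

\bibitem{BKN} D.~Bartl, M.~Kupper and A.~Neufeld. Pathwise superhedging on
prediction sets. \emph{Finance Stoch.} 24, 2020. arXiv:1711.02764.

\bibitem{BLW} I.~Berkes, W.~Liu and W.~B.~Wu. Koml\'os--Major--Tusn\'ady
approximation under dependence. \emph{Ann. Probab.} 42, 2014.

\bibitem{Bolthausen} E.~Bolthausen. Exact convergence rates in some martingale
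central limit theorems. \emph{Ann. Probab.} 10, 1982.

\bibitem{Borell} C.~Borell. The Brunn--Minkowski inequality in Gauss space.
\emph{Invent. Math.} 30, 1975.

\bibitem{CG} E.~Cl\'ement and A.~Gloter. An application of the KMT construction to
the pathwise weak error in the Euler approximation of one-dimensional diffusion
process with linear diffusion coefficient. \emph{Ann. Appl. Probab.} 27, 2017.

\bibitem{CF} R.~Cont and D.-A.~Fourni\'e. Change of variable formulas for
non-anticipative functionals on path space. \emph{J. Funct. Anal.} 259, 2010.

\bibitem{Davie} A.~M.~Davie. KMT theory applied to approximations of SDE. In
\emph{Stochastic Analysis and Applications 2014}. Springer, 2014.

\bibitem{Dvoretzky} A.~Dvoretzky. Asymptotic normality for sums of dependent
random variables. In \emph{Proc. Sixth Berkeley Symposium}, vol.~II, 1972.

\bibitem{EJS} N.~El Karoui, M.~Jeanblanc-Picqu\'e and S.~E.~Shreve. Robustness of
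the Black and Scholes formula. \emph{Math. Finance} 8, 1998.

\bibitem{FL} G.~Flint and T.~Lyons. Pathwise approximation of SDEs by coupling
piecewise abelian rough paths. Preprint, 2015.

\bibitem{FPSS} J.-P.~Fouque, G.~Papanicolaou, R.~Sircar and K.~S{\o}lna. Singular
perturbations in option pricing. \emph{SIAM J. Appl. Math.} 63, 2003.

\bibitem{FH} P.~K.~Friz and M.~Hairer. \emph{A Course on Rough Paths}. Second
edition, Springer, 2020.

\bibitem{FV} P.~K.~Friz and N.~B.~Victoir. \emph{Multidimensional Stochastic
Processes as Rough Paths}. Cambridge University Press, 2010.

\bibitem{Hobson} D.~G.~Hobson. Volatility misspecification, option pricing and
superreplication via coupling. \emph{Ann. Appl. Probab.} 8, 1998.

\bibitem{KMT} J.~Koml\'os, P.~Major and G.~Tusn\'ady. An approximation of partial
sums of independent RV's, and the sample DF.~I. \emph{Z. Wahrsch. Verw. Gebiete}
32, 1975.

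\bibitem{Lyons} T.~J.~Lyons. Uncertain volatility and the risk-free synthesis of
derivatives. \emph{Appl. Math. Finance} 2, 1995.

\bibitem{MR} F.~Merlev\`ede and E.~Rio. Strong approximation for additive
functionals of geometrically ergodic Markov chains. \emph{Electron. J. Probab.}
20, 2015.

\bibitem{Mykland} P.~A.~Mykland. Conservative delta hedging. \emph{Ann. Appl.
Probab.} 10, 2000.

\bibitem{Riga} C.~Riga. \emph{Pathwise functional calculus and applications to
continuous-time finance}. PhD thesis, Scuola Normale Superiore and Universit\'e
Pierre et Marie Curie, 2015. arXiv:1602.04523.

\bibitem{SS} A.~Schied and M.~Stadje. Robustness of delta hedging for
path-dependent options in local volatility models. \emph{J. Appl. Probab.} 44,
2007.

\bibitem{Strassen65} V.~Strassen. The existence of probability measures with given
marginals. \emph{Ann. Math. Statist.} 36, 1965.

\bibitem{Strassen67} V.~Strassen. Almost sure behavior of sums of independent
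random variables and martingales. In \emph{Proc. Fifth Berkeley Symposium},
vol.~II, 1967.

\bibitem{Talagrand} M.~Talagrand. Transportation cost for Gaussian and other
product measures. \emph{Geom. Funct. Anal.} 6, 1996.

\bibitem{TT} D.~Talay and L.~Tubaro. Expansion of the global error for numerical
schemes solving stochastic differential equations. \emph{Stochastic Anal. Appl.}
8, 1990.

\bibitem{Zaitsev} A.~Yu.~Zaitsev. Multidimensional version of the results of
Koml\'os, Major and Tusn\'ady for vectors with finite exponential moments.
\emph{ESAIM Probab. Statist.} 2, 1998.

\end{thebibliography}

\end{document}
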